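\documentclass[12pt,leqno]{article}
\usepackage{enumerate}
\usepackage{a4wide}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\rhobar}{\overline{\rho}}
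\newcommand{\loc}{\langle\Gamma\rangle}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hspace*{.5cm}\hfill$\Box$\medskip}

\begin{document}

\title{Level raising and\\ $\mu$-invariants of Hida families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix an odd ordinary two-dimensional mod~$p$ representation of the absolute
Galois group of $\QQ$, a tame level, and a number field $L$ whose Galois closure
has degree prime to $p$. Suppose that the image is large over this closure.
We prove that, for all primes $q$ outside a set of density zero, every Hida family
obtained by raising the level at $q$ has a cotorsion Selmer group with vanishing
$\mu$-invariant over the cyclotomic $\ZZ_p$-extension of $L$. In the same sense,
almost all newforms of a given weight satisfy Mazur's cotorsion conjecture
over $L$. The field $L$ need not be solvable, and nothing is assumed about the
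residual Selmer group.
\end{abstract}

\section{Introduction}

Mazur conjectured in \cite{M} that the Selmer group of an abelian variety with good
ordinary reduction above $p$ is cotorsion over the cyclotomic $\ZZ_p$-extension
$L_\infty$ of any number field $L$. Greenberg extended the question to ordinary
representations and their deformations (\cite{G1}, \cite{G2}). He also conjectured
that the $\mu$-invariant of an elliptic curve over $\QQ$ with irreducible
$p$-torsion is zero (\cite{G3}, conjecture~1.11). By Emerton, Pollack and Weston
\cite{EPW}, this vanishing depends only on the residual representation. It would
imply that the two-variable characteristic ideal of each Hida family with that
residual representation is prime to $p$. This weaker assertion is also open in general.

We prove the two-variable assertion and Mazur's conjecture for almost all
families and forms arising from level raising. Let $p\ge 5$ be a prime, $k$ a finite
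field of characteristic $p$, and $\rhobar:G_\QQ\to\GL_2(k)$ a continuous odd
representation. Write $G_l$ and $I_l$ for decomposition and inertia groups. The
following two conditions are in force throughout.
\begin{enumerate}[(A)]
\item The space of $\rhobar$ has a $G_p$-stable line with unramified quotient, and
the characters of $G_p$ on the line and on the quotient are distinct. We fix such
a line.
\item The Galois closure $\widetilde L$ of $L$ has degree prime to $p$, and
$\rhobar(G_{\widetilde L})$ contains $\SL_2(\FF_p)$.
\end{enumerate}

Put $W=W(k)$ and $\Gamma=\Gal(\QQ_\infty/\QQ)=\Gal(L_\infty/L)$. Let $A$ be a complete
Noetherian local $W$-algebra with finite residue field. A continuous, finitely
ramified lift $\rho:G_\QQ\to\GL_2(A)$ of $\rhobar$ is {\em ordinary} if the fixed
line lifts to a $G_p$-stable direct summand $\rho^+$ with unramified quotient
$\rho^-$. By (A) this summand is unique. With $A^\vee$ the Pontryagin dual, put
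$D=\rho\otimes_AA^\vee$ and $D^-=\rho^-\otimes_AA^\vee$. We denote by $X_L(\rho)$ the
Pontryagin dual of Greenberg's Selmer group
$$\ker\Big(H^1(L_\infty,D)\to\prod_{v\nmid p}H^1(L_{\infty,v},D)\times
\prod_{v\mid p}H^1(I_v,D^-)\Big).$$
It is a finitely generated $A[[\Gamma]]$-module.

We call $\rho$ {\em special at} a prime $q\neq p$ if
$q\,(\tr\,\rho(\phi))^2=(1+q)^2\det\rho(\phi)$ for a lift $\phi\in G_q$ of the
arithmetic Frobenius. This holds for the representation of a newform, or of a
primitive Hida family, whose level is divisible exactly once by $q$ and whose character
is unramified at $q$. A form or family is said to {\em lift} $\rhobar$ if its
representation is an ordinary lift after an extension of scalars. Finally, let $S$
be any finite set of primes containing $p$ and the primes ramified in $\rhobar$.

\begin{thm}\label{hidathm}
There is a set of primes $q$ of density one with the following property. Let
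$\rho:G_\QQ\to\GL_2(\II)$ be the representation of a Hida family lifting $\rhobar$,
where $\II$ is a normal domain finite over the weight algebra. Suppose that $\rho$ is
unramified outside $S\cup\{q\}$ and special at $q$.

Then $X_L(\rho)$ is a torsion $\II[[\Gamma]]$-module with $\mu$-invariant zero,
that is, its localisation at every height one prime containing $p$ vanishes.
\end{thm}

\begin{thm}\label{formthm}
Let $w\ge2$ be an integer. There is a set of primes $q$ of density one with the
following property. If $g$ is a newform of weight $w$ and level prime to $p$ which
lifts $\rhobar$, and if $\rho_g$ is unramified outside $S\cup\{q\}$ and special at
$q$, then $X_L(\rho_g)$ is torsion over the Iwasawa algebra.
\end{thm}

As an example, take any number field $L$ and any elliptic curve $E/\QQ$ without
complex multiplication. By \cite{Se}, conditions (A) and (B) hold for $E[p]$ at all
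sufficiently large good ordinary primes $p$. The primes $q$ of good reduction with
$a_q(E)\equiv\pm(q+1)\bmod p$ have positive density. For each of them, Ribet's
theorem \cite{Ri1} gives a congruent newform of weight two which is special at $q$,
and this form lies in a Hida family \cite{H}. The two theorems apply for all of
these $q$ apart from a set of density zero.

These results fall short of the conjectures themselves. They say nothing about a
form or family prescribed in advance, such as $E$, and they do not show that the
one-variable $\mu$-invariant vanishes. They do show that it becomes arbitrarily
small among congruent forms (proposition~\ref{smallmu}).

For $L$ abelian over $\QQ$, the cotorsion property of newforms is a theorem of Kato
\cite{K}, using Rohrlich's non-vanishing result \cite{Ro}. For non-abelian $L$, the
results we know require special fields together with a non-vanishing hypothesis, as
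in \cite{KLZ}, or prior knowledge that some Selmer group is finite. On the
$\mu$-invariant of a fixed elliptic curve over $\QQ$, Chakravarthy \cite{C} proved
$\mu\le 1$ for all large $p$, and the recent preprint \cite{P1} proves $\mu=0$ for all
large $p$. In the present note $p$ is fixed and the base field is general.

The proof runs as follows. The Selmer group of a lift is presented by a square
matrix. At the first congruence level where the lift ramifies at $q$, this matrix
acquires a term determined by the Frobenius of $q$ in a fixed Heisenberg extension.
For almost all $q$ that term is so general that the determinant cannot vanish.

Several ingredients have precedents. The control of deformations by auxiliary primes
is Ramakrishna's idea \cite{Ra}. The variation of Selmer complexes through Bockstein
maps is due to Nekov\'a\v{r} \cite{N}; see also \cite{LL}. Evaluating a triple product
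by Frobenius elements in a Heisenberg extension goes back to R\'edei, and was applied
to Selmer groups by Smith \cite{Sm}. Locally trivial cup products of Selmer classes
are also used, for Euler systems, in \cite{P2}.

Section~2 introduces the matrices and computes their variation. Section~3 contains
two density statements about auxiliary primes. The theorems are proved in section~4,
and section~5 gives consequences for abelian varieties and for one-variable
$\mu$-invariants.

\section{Selmer complexes}

Enlarging $k$ affects neither the hypotheses nor the conclusions. By (B) we may
therefore write
$$\mathrm{Ind}_{G_L}^{G_\QQ}W=\bigoplus_\sigma\sigma^{m_\sigma},$$
where each $\sigma:\Gal(\widetilde L/\QQ)\to\GL_d(W)$ has absolutely irreducible
reduction. We fix one such $\sigma$. Let $\chi$ be the $p$-adic cyclotomic character
and $\kappa:G_\QQ\to\Gamma$ the projection, and identify $A[[\Gamma]]$ with $A[[T]]$.

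We write $A\loc$ for the localisation of $A[[\Gamma]]$ at the prime ideal
$\fm_AA[[\Gamma]]$. If $A$ is finite, then $A\loc=A((T))$. If $A$ is a discrete
valuation ring, so is $A\loc$, with the same uniformiser. Put
$$K=k((T)),\qquad V=\rhobar\otimes\sigma\otimes K(\kappa),\qquad V^*=\Hom_K(V,K(1)).$$
The fixed line gives a subspace $V^+\subset V$, and $V^{*+}$ denotes its annihilator.
By (B), the linear span of the image of $\rhobar\otimes\sigma$ contains
$\Mat_2(k)\otimes1$. It hence contains every $1\otimes\sigma(g)$, and so it is the full
matrix algebra. Thus $V$ and $V^*$ are absolutely irreducible.

Let $\rho$ be an ordinary lift over $A$. Let $\Sigma\ni p$ be a finite set of primes
containing those ramified in $\rho$ or $\sigma$, and let $G_\Sigma$ be the Galois group
of the maximal extension of $\QQ$ unramified outside $\Sigma$ and $\infty$. With
$\TT=\rho\otimes\sigma\otimes A[[\Gamma]](\kappa)$ and its quotient $\TT^-$, we form
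the complex of continuous cochains
$$C(\rho)=\mathrm{Cone}\big(C^\bullet(G_\Sigma,\TT)\to C^\bullet(G_p,\TT^-)\big)[-1].$$
It is a perfect complex of $A[[\Gamma]]$-modules, and its formation commutes with
derived change of coefficients (\cite{N}, chapters 3 and~4; \cite{FK}, proposition
1.6.5). We write $\tH^i(V)$ for the cohomology of $C(\rhobar)\otimes K$, and define
$\tH^i(V^*)$ in the same way using $V^{*+}$.

\begin{lem}\label{dimlem}
For $l\ne p$, all cohomology groups of $G_l$ in $V$ and $V^*$ vanish. The groups
$\tH^i(V)$ vanish for $i\ne1,2$, and $\tH^1(V)$ and $\tH^2(V)$ have the same dimension
$r$. Up to quasi-isomorphism, $C(\rho)\otimes A\loc$ does not depend on $\Sigma$.
\end{lem}

\pf
The character $\kappa$ has infinite order on every $G_l$, whereas $\rhobar$, $\sigma$
and $\chi\bmod p$ have finite image. So no subquotient of $V$ or $V^*$ has non-zero
$G_l$-invariants. By local duality the local groups $H^2$ vanish too. The local Euler
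characteristic formula now gives the first assertion, as well as
$\dim H^1(G_p,V/V^+)=d$. Since $\rhobar$ is odd, the global formula gives
$\dim H^1(G_\Sigma,V)-\dim H^2(G_\Sigma,V)=d$. This proves the second assertion.

Adding a prime $l$ to $\Sigma$ changes the cohomology of $V$ by the cohomology of
$G_l/I_l$ in $V(-1)$, which is zero. The case of general $A$ follows by Nakayama's
lemma.
\qed

Every class in $\tH^1(V)$ is represented by a cocycle $x$ with $x(G_p)\subset V^+$,
and similarly for $V^*$. Poitou--Tate duality (\cite{N}, theorem 6.3.4) gives a perfect
pairing $\tH^2(V)\times\tH^1(V^*)\to K$. We need its usual description by cochains.
Let $a\in Z^2(G_\Sigma,V)$ take values in $V^+$ on $G_p\times G_p$, and let
$y\in Z^1(G_\Sigma,V^*)$ satisfy $y(G_p)\subset V^{*+}$. For $l\ne p$ let $y_l\in V^*$
be the unique element with $y|_{G_l}=dy_l$, and put $y_p=0$. If $a\cup y=d\eta$, then
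\begin{equation}\label{pairing}
\langle a,y\rangle=\sum_{l\in\Sigma}\inv_l(a\cup y_l-\eta).
\end{equation}

We fix cocycles $x_1,\dots,x_r$ and $y_1,\dots,y_r$ of this kind representing bases of
$\tH^1(V)$ and $\tH^1(V^*)$, and give $\tH^2(V)$ the dual basis. The ring $A\loc$ is
local. So by lemma~\ref{dimlem}, $C(\rho)\otimes A\loc$ is quasi-isomorphic to a complex
$$A\loc^r\xrightarrow{\ M\ }A\loc^r$$
in degrees $1$ and $2$, with $M\equiv0\bmod\fm_A$. If the quasi-isomorphism induces our
bases modulo $\fm_A$, we call $M$ a {\em Selmer matrix} of $\rho$.

Quasi-isomorphic minimal complexes are isomorphic. Hence the Selmer matrices of $\rho$
are exactly the matrices $PMQ$ with $P\equiv Q\equiv1\bmod\fm_A$. They are preserved
by base change, and along a surjection of coefficient rings every Selmer matrix of
the image of $\rho$ lifts to one of $\rho$. When $r=0$ we put $\det M=1$.

\begin{lem}\label{complem}
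Let $M_\sigma$ be a Selmer matrix of $\rho$ for each $\sigma$. Up to the involution
$\gamma\mapsto\gamma^{-1}$ of $\Gamma$, one has
$$X_L(\rho)\otimes_{A[[\Gamma]]}A\loc\cong\bigoplus_\sigma
\mathrm{coker}(M_\sigma^t)^{m_\sigma}.$$
\end{lem}

\pf
Let $C$ be the direct sum of the complexes for the various $\sigma$, with multiplicities
$m_\sigma$. By Shapiro's lemma, $C\otimes^{\mathbf L}A[[\Gamma]]^\vee$ is the
corresponding cone for $D$ and $D^-$ over $L_\infty$. The Pontryagin dual of its $H^1$
is $H^{-1}(\mathrm{RHom}(C,A[[\Gamma]]))$, which localises to the right-hand side.

This $H^1$ differs from Greenberg's Selmer group by subquotients of finitely many
local groups. These are $H^0(L_{\infty,v},D^-)$ and the unramified part of
$H^1(L_{\infty,v},D^-)$ for $v\mid p$, and $H^1(L_{\infty,v},D)$ for the other $v$ above
$\Sigma$. Their duals are finitely generated over $A$. Each is therefore killed by a
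monic polynomial in $T$, which is a unit of $A\loc$.
\qed

Let $\ad=\Mat_2(k)$ with the adjoint action of $\rhobar$, let $\fb\subset\ad$ be the
stabiliser of the fixed line, and put $\ad^*=\Hom_k(\ad,k(1))$. For a finite
$k$-vector space $I$, we call a cocycle $h\in Z^1(G_\Sigma,\ad\otimes I)$
{\em admissible} if $h(G_p)\subset\fb\otimes I$. In that case we set
$$B(h)=\big(\langle h\cup x_j,y_i\rangle\big)_{i,j}\in\Mat_r(K\otimes_kI).$$

\begin{lem}\label{varlem}
Let $A$ be finite and let $I\subset\fm_A$ be an ideal with $\fm_AI=0$. Let $\rho_1$
and $\rho_2$ be ordinary lifts over $A$ which are equal modulo $I$. After conjugating
$\rho_2$ by an element of $1+\Mat_2(I)$, one has $\rho_2=(1+h)\rho_1$ with $h$
admissible. If $M$ is a Selmer matrix of $\rho_1$, then $M+B(h)$ is one of $\rho_2$.
\end{lem}

\pf
The summands $\rho_1^+$ and $\rho_2^+$ agree modulo $I$, so such a conjugation makes
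them equal. This gives the first assertion.

The pair $(\rho_1,\rho_2)$ is an ordinary lift over $A\times_{A/I}A$. Since the first
projection is surjective, this lift has a Selmer matrix of the form $(M,M')$. Then
$M'$ is a Selmer matrix of $\rho_2$. Now apply the ring homomorphism
$$A\times_{A/I}A\to(A/\fm_A)\oplus I,\qquad(a,b)\mapsto(\overline a,b-a).$$
It shows that $M'-M$ is a Selmer matrix of the first order lift $(1+h)\rhobar$. Hence
$M'-M$ is the matrix of the connecting map $\tH^1(V)\to\tH^2(V)\otimes I$ of that lift.
On cochains this map is $x\mapsto h\cup x$.
\qed

We next express $B(h)$ by local terms. Consider the equivariant pairing
$$V\times V^*\to\ad^*\otimes K,\qquad a\cdot b=\big(n\mapsto b(na)\big).$$
Its values span $\ad^*\otimes K$, because $\ad\otimes K$ acts faithfully on $V$.

\begin{lem}\label{epslem}
There are a finite set $\Sigma_0\supset S$ and continuous cochains
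$\epsilon_{ij}:G_{\Sigma_0}\to\ad^*\otimes K$ such that $d\epsilon_{ij}=x_j\cup y_i$.
\end{lem}

\pf
By lemma~\ref{dimlem}, the class of $x_j\cup y_i$ is trivial at each $l\ne p$. At $p$
the cocycle takes values in $\fb^\perp\otimes K$. The group $H^2(G_p,\fb^\perp)$ is
dual to $H^0(G_p,\ad/\fb)$, which vanishes by (A). So the class is everywhere locally
trivial in $H^2(G_\QQ,\ad^*)\otimes K$. It suffices to show that it is zero there. By
Poitou--Tate duality, we must show that an everywhere locally trivial class in
$H^1(G_\QQ,\ad)$ vanishes.

By Chebotarev's theorem, such a class is inflated from the projective image of
$\rhobar$ and is trivial on its cyclic subgroups. By Dickson's classification, this
image is conjugate to $\mathrm{PSL}_2(F)$ or $\mathrm{PGL}_2(F)$ for a finite field $F$.
If $F=\FF_p$, the Sylow $p$-subgroup is cyclic and we are done. Otherwise
$H^1(\SL_2(F),\ad)=0$, by \cite{DDT}, lemma~2.48, and because $\SL_2(F)$ is perfect.
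\qed

If $g\in G_{\Sigma_0}$ and $\kappa(g)\ne1$, then $g-1$ is invertible on $V^*$. For such
$g$ we define an element $\theta(g)$ of the $K$-vector space
$\cN=\Mat_r(\ad^*\otimes K)$ by
$$\theta(g)_{ij}=\epsilon_{ij}(g)+x_j(g)\cdot g(g-1)^{-1}y_i(g).$$

\begin{prop}\label{localprop}
For every finite set $\Sigma_1\supset\Sigma_0$ there is a finite-dimensional
$k$-subspace $U\subset K$ with the following property. Let $q\notin\Sigma_1$, and let
$\phi\in G_{\Sigma_0}$ be any Frobenius element at $q$. Let
$h\in Z^1(G_{\Sigma_1\cup\{q\}},\ad\otimes I)$ be admissible and ramified at $q$. Then
there is a non-zero $k$-linear map $\nu:\ad^*\to I$ such that
$$B(h)\in\nu(\theta(\phi))+\Mat_r(U\otimes_k I),$$
where $\nu$ is applied to each entry.
\end{prop}

\pf
We drop the indices $i,j$. Since $h\cup x\cup y=d(-h\cup\epsilon)$,
formula~(\ref{pairing}) gives
$$\langle h\cup x,y\rangle=\sum_{l\in\Sigma_1\cup\{q\}}\inv_l(h\cup\epsilon_l),
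\qquad\epsilon_l=\epsilon|_{G_l}+x\cup y_l.$$
For $l\ne p$ the cochain $\epsilon_l$ is a cocycle, and $\epsilon_p$ is a cocycle modulo
$\fb^\perp$. So for $l\in\Sigma_1$, the term at $l$ is a linear function of the class of
$h$ in $H^1(G_l,\ad)\otimes I$, or in $H^1(G_p,\fb)\otimes I$ if $l=p$. The groups
$H^1(G_l,\ad)$ and $H^1(G_p,\fb)$ are finite. We let $U$ be the span of the values of
these linear functions on them.

At $q$ the cocycle $\epsilon_q$ is unramified. As $y_q=(\phi-1)^{-1}y(\phi)$, we have
$\epsilon_q(\phi)=\theta(\phi)$. Evaluation at $\phi$ identifies the unramified
cocycles $c$ with values in $\ad^*$ with $\ad^*$ itself. We may thus define
$\nu(c(\phi))=\inv_q(h\cup c)$. The unramified classes are exact annihilators of each
other under local duality, and $h$ is ramified, so $\nu\ne0$.
\qed

\section{On auxiliary primes}

All measures in this section are Haar probability measures. We first show that the
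values of $\theta$ satisfy no algebraic relation.

\begin{prop}\label{genprop}
Let $\Phi$ be a non-zero polynomial function on $\cN$. The set of $g\in G_{\Sigma_0}$
with $\kappa(g)\ne1$ and $\Phi(\theta(g))\ne0$ is open and has measure one.
\end{prop}

\pf
The set is open by continuity, and $\ker\kappa$ has measure zero. Write $G=G_{\Sigma_0}$,
and let $G_1$ be the common kernel of $\rhobar$, $\sigma$, $\chi\bmod p$ and $\kappa$.
Choose $\gamma$ in the kernel of the first three with $t=\kappa(\gamma)\ne1$. Then
$\gamma$ is central in $G/G_1$, and it acts as $t$ on $V$ and as $t^{-1}$ on $V^*$.
It follows that $V\not\cong V^*$ and that $H^1(G/G_1,V)=H^1(G/G_1,V^*)=0$. In
particular, the $x_j$ remain linearly independent on $G_1$, and so do the $y_i$.

Consider the $G$-equivariant homomorphism
$$\xi=(x_1,\dots,x_r,y_1,\dots,y_r):G_1\to V^r\oplus V^{*r}.$$
Its image spans the target over $K$. Otherwise it would be killed by a non-zero
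equivariant map to $V$ or to $V^*$, and by Schur's lemma this would be a linear
relation among the $x_j$ or among the $y_i$. The image is compact, and it is stable
under $\gamma+\gamma^{-1}-2$, which acts as the non-zero scalar $s=t+t^{-1}-2$. So it is
a module over $\FF_p[[s]]$.

Put $Z=\ker\xi$ and $\epsilon=(\epsilon_{ij})$. The defining equation of $\epsilon_{ij}$
reads
$$\epsilon_{ij}(gg')=\epsilon_{ij}(g)+g\epsilon_{ij}(g')-x_j(g)\cdot gy_i(g').$$
It shows that $\epsilon$ is a homomorphism on $Z$, and that
\begin{equation}\label{shift}
\theta(zg)=\epsilon(z)+\theta(g)\qquad(z\in Z).
\end{equation}
For $u,v\in G_1$ the commutator $uvu^{-1}v^{-1}$ lies in $Z$, and
$$\epsilon_{ij}(uvu^{-1}v^{-1})=\epsilon_{ij}(uv)-\epsilon_{ij}(vu)
=x_j(v)\cdot y_i(u)-x_j(u)\cdot y_i(v).$$
The right-hand side comes from a $K$-bilinear map in $\xi(u)$ and $\xi(v)$, whose
values on $V^r\oplus V^{*r}$ span $\cN$. By the properties of the image of $\xi$, we can
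choose a basis $e_1,\dots,e_m$ of $\cN$ among the values of $\epsilon$ on commutators,
and $\epsilon(Z)$ then contains $N_0=\bigoplus_a\FF_p[[s]]e_a$.

Let $Z_0\subset Z$ be the preimage of $N_0$. The map $\epsilon$ carries the measure of
$Z_0$ to that of $N_0$. A non-zero polynomial over $K$ vanishes only on a null subset of
$\FF_p[[s]]^m$, as one sees by induction on $m$. So by (\ref{shift}), for each
$g\notin\ker\kappa$ we have $\Phi(\theta(zg))\ne0$ for almost all $z\in Z_0$. Fubini's
theorem on $Z_0\times G$ completes the proof.
\qed

The second statement bounds the depth of level raising congruences. Let
$\Lambda=W[[1+p\ZZ_p]]$ be the weight algebra. The determinant of an ordinary lift over
$A$, restricted to $I_p$, factors through $\chi:I_p\to\ZZ_p^*$. This makes $A$ a
$\Lambda$-algebra. Let $R_S$ be the universal ring for ordinary deformations of
$\rhobar$ unramified outside $S$. Its formation commutes with finite extensions of $k$.
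We use the following consequence of the modularity theorems (\cite{W}, \cite{TW},
\cite{D}, with \cite{KW} for the modularity of $\rhobar$).

\begin{thm}[Wiles, Taylor, Diamond, Khare, Wintenberger]\label{finthm}
If $\rhobar$ is odd, satisfies {\rm(A)} and is absolutely irreducible over
$\QQ(\mu_p)$, then $R_S$ is a finite $\Lambda$-module.
\end{thm}

The last hypothesis follows from (B). By a {\em weight} we mean a height one prime
$\fa$ of $\Lambda$ such that the group element $[1+p]$ has infinite order in
$(\Lambda/\fa)^*$. Examples are the ideal $(p)$ and the kernel of $[u]\mapsto u^{w-1}$
for $w\ge2$. Fix a weight and put $R=R_S/\fa R_S$, with universal representation
$\rho_R$. For $g\in G_S$ let
$$\tau(g)=\chi(g)(\tr\,\rho_R(g))^2-(1+\chi(g))^2\det\rho_R(g)\in R.$$

\begin{prop}\label{tightprop}
The sets $\Omega_n=\{g\in G_S\mid\fm_R^n\subset\tau(g)R\}$ are open, and their measure
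tends to one as $n\to\infty$.
\end{prop}

\pf
By Nakayama's lemma, membership in $\Omega_n$ depends only on $\tau(g)$ modulo
$\fm_R^{n+1}$, so $\Omega_n$ is open. By theorem~\ref{finthm}, $R$ has dimension at most
one and thus only finitely many non-maximal primes $\fp$. If $\tau(g)$ lies in none of
them, then $g$ lies in some $\Omega_n$. It therefore suffices to prove that
$\{g\mid\tau(g)\in\fp\}$ is a null set for each such $\fp$.

The ring $R/\fp$ contains $\Lambda/\fa$. Let $F$ be its fraction field and $\rho_F$ the
resulting representation. The identity component of the Zariski closure of its image
is not scalar, since some element of $I_p$ has two eigenvalues whose ratio has infinite
order. If this component were solvable, it would fix exactly one or two lines over
$\overline F$. The image of $\rho_F$, and hence that of $\rhobar$, would then be
solvable, contrary to (B). So the Zariski closure contains $\SL_2$.

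Our set is the preimage of a Zariski closed set under
$(\rho_F,\chi):G_S\to\GL_2(F)\times F^*$. Suppose that it has positive measure. Choose a
minimal Zariski closed subset $Y$ of that closed set whose preimage still has positive
measure. By minimality, distinct translates of $Y$ under $G_S$ meet in sets with null
preimage. There are thus only finitely many translates, and the stabiliser $H$ of $Y$
in $G_S$ is open.

Consequently $\tau\bmod\fp$ vanishes on some coset $Hg$. Then $(\tr\,\rho_F(ug))^2$ is
constant for $u$ in the commutator subgroup of $H$. The image of that subgroup is
Zariski dense in $\SL_2$, so this is impossible.
\qed

\section{Proof of the main theorems}

We treat characteristic zero and characteristic $p$ together. Let $\cO$ be a complete
discrete valuation ring which is a local $W$-algebra, with uniformiser $\pi$ and finite
residue field $k'$. An ordinary lift over $\cO$ {\em has weight} $\fa$ if $\fa$ is the
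kernel of $\Lambda\to\cO$.

\begin{thm}\label{dvrthm}
Fix $S$, $\sigma$ and a weight $\fa$. The following holds for all primes $q$ in a set
of density one. Let $\rho$ be an ordinary lift of weight $\fa$ over any such ring $\cO$,
unramified outside $S\cup\{q\}$ and special at $q$, and let $M$ be a Selmer matrix of
$\rho$. Then $\det M\ne0$.
\end{thm}

\pf
Let $\delta>0$, and choose $n\ge1$ such that $\Omega_n$ has measure greater than
$1-\delta$. We begin with some choices which depend on $n$, but not on $q$, $\cO$ or
$\rho$.

Let $R_n$ be the finite ring $R/\fm_R^n$, and let $\rho_n$ be the image of $\rho_R$.
Write $R_n=P/J$ with $P=W[[X_1,\dots,X_c]]$. Let $\cJ$ be the set of ideals $J'$ with
$\fm_PJ\subset J'\subset J$ such that $\rho_n$ lifts to an ordinary representation of
$G_\QQ$ over $P/J'$, with any finite ramification. The set $\cJ$ is finite. For each
$J'\in\cJ$ we choose one such lift $\rho_{J'}$ and a Selmer matrix $M_{J'}$ of it. Let
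$\Sigma_1\supset\Sigma_0$ be a finite set containing all primes ramified in these
lifts, and let $U$ be the space given by proposition~\ref{localprop}.

The ring $W\loc$ is a discrete valuation ring with uniformiser $p$ and residue field
$K$, and $(P/J')\loc=(P/J')\otimes_WW\loc$. So there is a finite set
$\mathcal F\subset W\loc$, containing $1$, with two properties: the entries of all the
$M_{J'}$ are $P$-linear combinations of elements of $\mathcal F$, and $U$ lies in the
$k$-span of the reduction of $\mathcal F$.

Let $\cU$ be the intersection of $W\loc$ with the $W[1/p]$-span of all products of $r$
elements of $\mathcal F$. It is the unit ball of a norm on a finite-dimensional
$W[1/p]$-space, so it has a finite $W$-basis $u_1,\dots,u_b$. By construction the
reductions of the $u_a$ are linearly independent over $k$. They span a finite set
$\overline\cU\subset K$. Since $k'((T))=K\otimes_kk'$, we have for every $\cO$:
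\begin{enumerate}
\item[$(*)$] If $c_a\in\cO$ are not all zero, then $\sum c_au_a\in\cO\loc$ has valuation
$v=\min_av_\pi(c_a)$, and the reduction of $\pi^{-v}\sum c_au_a$ lies in
$\overline\cU\otimes_kk'$.
\end{enumerate}

Use a $k$-basis of $\ad^*$ to put coordinates on $\cN$. There are only finitely many
non-zero polynomials on $\cN$ of degree at most $r$ with coefficients in $\overline\cU$.
Let $\Omega$ be the set of $g\in G_{\Sigma_0}$ which map into $\Omega_n$, satisfy
$\kappa(g)\ne1$, and are such that none of these polynomials vanishes at $\theta(g)$.
By propositions \ref{genprop} and~\ref{tightprop}, $\Omega$ is open and has measure
greater than $1-\delta$. By Chebotarev's theorem, the primes $q\notin\Sigma_1$ having
a Frobenius element $\phi$ in $\Omega$ have lower density at least $1-\delta$. As
$\delta$ is arbitrary, it suffices to prove the assertion for these $q$.

Let $\rho$ be as in the statement. If $\rho\bmod\pi^e$ is unramified at $q$, it arises
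from a homomorphism $R\to\cO/\pi^e$. This homomorphism kills $\tau(\phi)$, because
$\rho$ is special at $q$. Hence it factors through $R_n$. That cannot happen for all $e$,
since $\Lambda/\fa$ embeds into $\cO$. We let $e\ge1$ be the largest such integer, and
conjugate $\rho$ so that $\rho\bmod\pi^e$ equals the image of $\rho_n$.

Lift $P\to R_n\to\cO/\pi^e$ to a local homomorphism $\psi:P\to\cO$, and put
$$J'=J\cap\psi^{-1}(\pi^{e+1}\cO),\qquad I=\pi^e\cO/\pi^{e+1}\cO.$$
We claim that $J'\in\cJ$. It contains $\fm_PJ$, as $\psi(J)\subset\pi^e\cO$. The pair
$(\rho_n,\rho)$ is an ordinary lift over the ring
$$A=R_n\times_{\cO/\pi^e}\cO/\pi^{e+1}.$$
The kernel of $A\to R_n$ is $I$, which is killed by $\fm_A$. Moreover $P/J'$ is a
subring of $A$ mapping onto $R_n$. Any $k$-linear complement $I'$ of $J/J'$ in $I$ is an
ideal of $A$, and $A/I'\cong P/J'$. This gives an ordinary lift of $\rho_n$ over $P/J'$
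and proves the claim.

The lifts $\psi\circ\rho_{J'}$ and $\rho$ over $\cO/\pi^{e+1}$ are equal modulo $I$. The
first is unramified at $q$ and the second is ramified. So the cocycle $h$ of
lemma~\ref{varlem} is ramified at $q$. By that lemma we may choose the Selmer matrix
$M$ of $\rho$ such that
$$M\equiv\psi(M_{J'})+B(h)\pmod{\pi^{e+1}}.$$
This choice changes $\det M$ only by a unit. Identify $I$ with $k'$ by means of $\pi^e$.
By proposition~\ref{localprop} and the choice of $\mathcal F$, we can write
$$M=M_0+\pi^eM_1,\qquad M_1\equiv\nu(\theta(\phi))\pmod\pi,$$
where the entries of $M_0$ are $\cO$-linear combinations of elements of $\mathcal F$
and $\nu:\ad^*\to k'$ is non-zero.

Let $Y$ be an $r\times r$ matrix of indeterminates. The polynomial $\det(M_0+\pi^eY)$
has coefficients in the $\cO$-span of $\cU$. It is non-zero, because its part of
degree $r$ is $\pi^{er}\det Y$. Let $v$ be the least valuation of its coefficients. By
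$(*)$, dividing by $\pi^v$ and reducing gives a non-zero polynomial $\Phi(Y)$ of degree
at most $r$ with coefficients in $\overline\cU\otimes k'$. We obtain
\begin{equation}\label{lead}
\pi^{-v}\det M\equiv\Phi\big(\nu(\theta(\phi))\big)\pmod\pi.
\end{equation}

The linear map $\nu:\cN\otimes_kk'\to\Mat_r(K\otimes_kk')$ is surjective and has
coefficients in $k'$. So $\Phi\circ\nu$ is again a non-zero polynomial of degree at most
$r$ with coefficients in $\overline\cU\otimes k'$. With a $k$-basis $(\alpha_i)$ of $k'$,
write $\Phi\circ\nu=\sum\alpha_i\Phi_i$, where the $\Phi_i$ have coefficients in
$\overline\cU$. Some $\Phi_i$ is non-zero, and then $\Phi_i(\theta(\phi))\ne0$ because
$\phi\in\Omega$. The $\alpha_i$ are linearly independent over $K$, so the right-hand
side of (\ref{lead}) is non-zero.
\qed

\noindent{\bf Proof of theorem \ref{hidathm}.}
Apply theorem~\ref{dvrthm} with $\fa=(p)$ to each of the finitely many $\sigma$, and
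intersect the resulting sets of primes. Let $M_\sigma$ be Selmer matrices of the family.
The height one primes of $\II[[\Gamma]]$ containing $p$ are the ideals
$\fP\II[[\Gamma]]$, where $\fP$ is a height one prime of $\II$ containing $p$.

For such a $\fP$, let $\cO$ be the normalisation of $\II/\fP$. As $\fP\cap\Lambda=(p)$,
the image of $\rho$ over $\cO$ has weight $(p)$. So $\det M_\sigma$ has non-zero image in
$\cO\loc$, and it is therefore a unit at $\fP\II[[\Gamma]]$. By lemma~\ref{complem}, the
localisation of $X_L(\rho)$ at this prime is zero. In particular $X_L(\rho)$ is torsion.
\qed

\noindent{\bf Proof of theorem \ref{formthm}.}
The determinant of $\rho_g$ equals $\chi^{w-1}$ on $I_p$. Hence the weight of $\rho_g$
is the kernel of $[u]\mapsto u^{w-1}$, independently of $g$. The result follows from
theorem~\ref{dvrthm}, applied to each $\sigma$, and lemma~\ref{complem}.
\qed

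\section{Two consequences}

The first consequence concerns rational points, which were the motivation for Mazur's
conjecture.

\begin{prop}\label{mwprop}
Let $L$ be any number field and $p\ge5$ a prime not dividing $[\widetilde L:\QQ]$. There
are infinitely many pairwise non-isogenous simple modular abelian varieties
$\mathcal A/\QQ$ for which $\mathcal A(L_\infty)$ is finitely generated.
\end{prop}

\pf
By Hilbert's irreducibility theorem with approximation at $p$, there is an elliptic
curve $E/\QQ$ with good ordinary reduction at $p$ such that $E[p]$ satisfies (B). It
also satisfies (A). For a set of primes $q$ of positive density, \cite{Ri1} provides a
newform $g$ of weight two and trivial character which is congruent to $E$ modulo a prime
$\fp\mid p$, and whose level divides $qN_E$ and is divisible by $q$. The form $g$ is
ordinary at $\fp$, since its level is prime to $p$ and $E[p]$ is reducible on $G_p$.
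By theorem~\ref{formthm}, $X_L(\rho_g)$ is torsion for infinitely many of these $q$.

Let $\mathcal A$ be attached to such a $g$, chosen in its isogeny class so that the
ring of integers $O$ of the coefficient field $F$ acts. The torsion subgroup of
$\mathcal A(L_\infty)$ is finite by \cite{Ri2}, say of order $t$. Hence, for every layer
$L_n$, the Kummer map from $\mathcal A(L_n)\otimes_OF_\fp/O_\fp$ to the Selmer group
over $L_\infty$ has finite kernel. The $O$-rank of $\mathcal A(L_n)$ is thus at most the
$\lambda$-invariant of $X_L(\rho_g)$.

Choose $n$ for which this rank is maximal. For $x\in\mathcal A(L_\infty)$ and
$\gamma\in\Gal(L_\infty/L_n)$, the point $\gamma x-x$ is then torsion. So
$t\mathcal A(L_\infty)\subset\mathcal A(L_n)$, and $\mathcal A(L_\infty)$ is finitely
generated.
\qed

For an ordinary lift over a ring $\cO$ of characteristic zero, we define $\mu_L$ to be
the length of $X_L\otimes\cO\loc$ divided by $v_\pi(p)$. This is the usual
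$\mu$-invariant, normalised so that $p$ has valuation one.

\begin{prop}\label{smallmu}
Consider a Hida family satisfying the conclusion of theorem~\ref{hidathm}. There is a
constant $c$ such that, for all large $n$, every specialisation $g$ of weight two whose
character has order $p^n$ on $1+p\ZZ_p$ satisfies $\mu_L(\rho_g)\le c\,p^{-n}$.
\end{prop}

\pf
After multiplication by a unit of $\II\loc$, the element
$\Delta=\prod_\sigma(\det M_\sigma)^{m_\sigma}$ lies in $\II[[T]]$. Let $\mathfrak c$ be
the ideal generated by its coefficients. By lemma~\ref{complem}, $\mu_L(\rho_g)$ is the
valuation of the image of $\mathfrak c$ under the specialisation.

By hypothesis no height one prime of $\II$ contains $\mathfrak c+p\II$. Hence this
ideal contains $([1+p]-1)^a$ for some $a$. The specialisation maps $[1+p]$ to
$(1+p)\zeta$ with $\zeta$ of order $p^n$. So the image of $([1+p]-1)^a$ has valuation
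$a/(p^n-p^{n-1})$. As soon as this number is less than one, it is an upper bound for
the valuation of the image of $\mathfrak c$.
\qed

If $\mu_L=0$ for one lift, then $r=0$ for every $\sigma$, and so $\mu_L=0$ for all
lifts. Take $L=\QQ$ and an elliptic curve with good ordinary reduction at $p$ satisfying
(B). Greenberg's conjecture for this curve is then equivalent to the assertion that the
non-zero $\mu$-invariants of the congruent ordinary forms of weight two, if there are
any, are bounded away from zero. We do not know how to prove this.

\end{document}
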